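\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{localthm}[lemma]{Local theorem}
\newtheorem{globalthm}[lemma]{Global theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\CP}{\mathbb{C}\mathrm P}
\newcommand{\cS}{\mathcal S^*}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\cosec}{cosec}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Polyhedral approximations by elementary means}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give short proofs of Petrunin's theorems on Lipschitz approximation of Riemannian manifolds by polyhedral spaces with a lower curvature bound.
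Necessity of his curvature condition is reduced to a linear differential inequality, and sufficiency is proved without the Nash embedding theorem.

The construction needs no assumption on the tangent bundle, which confirms his conjecture on global approximations.
\end{abstract}

\section*{Introduction}

\parbf{Cosectional curvature.}
Let $T$ be a vector space of dimension $m\ge2$.
For covectors $\xi$ and $\eta$, the square $(\xi\wedge\eta)^2$ is an algebraic curvature tensor on $T$.
If they are orthonormal, it is the curvature tensor of $\mathbb S^2\times\RR^{m-2}$.
Finite sums of such squares form a convex cone $\cS$.
For a quadratic form $A$, put
\[(A\wedge A)(X,Y,Z,W)=A(X,Z)A(Y,W)-A(X,W)A(Y,Z).\]
Following Anton Petrunin \cite{P}, we write $\cosec M\ge\kappa$ if the Riemannian manifold $(M,g)$ satisfies
\[\Rm-\kappa\, g\wedge g\in\cS\]
at every point.

Let $\MM^q[\kappa]$ be the model space of curvature $\kappa$.
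A \emph{$\kappa$-polyhedral space} is a length space triangulated by simplices of such model spaces.
Spaces $P_n$ \emph{Lipschitz converge} to $M$ if there are homeomorphisms $M\to P_n$ whose bi-Lipschitz constants tend to $1$.
The following is Theorem 0.1 in \cite{P}.

\begin{localthm}\label{local}
Let $M$ be a Riemannian $m$-manifold.
\begin{itemize}
\item[(a)] If $M$ is a Lipschitz limit of $m$-dimensional $\kappa$-polyhedral spaces with curvature $\ge\kappa$ in the sense of Alexandrov, then $\cosec M\ge\kappa$.
\item[(b)] If $\cosec M\ge\kappa+\varepsilon$ for some $\varepsilon>0$, then every point of $M$ has a neighborhood that is such a limit.
\end{itemize}
\end{localthm}

We prove part (b) in a stronger form.

\begin{globalthm}\label{global}
If $\cosec M\ge\kappa+\varepsilon$ for some $\varepsilon>0$, then $M$ itself is a Lipschitz limit of $m$-dimensional $\kappa$-polyhedral spaces with curvature $\ge\kappa$.
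\end{globalthm}

Here $M$ need not be compact or complete.
Theorem 0.2 in \cite{P} assumes in addition that a finite cover of $M$ has stably trivial tangent bundle, and it is conjectured there that this assumption can be dropped.

If $\kappa\ne0$, then an arbitrarily small rescaling improves the bound $\cosec\ge\kappa$.
So the two theorems give a criterion; for $\kappa=1$ it is Corollary 0.3 in \cite{P}.

\begin{corollary}
Let $\kappa\neq0$.
A Riemannian manifold $M$ is a Lipschitz limit of $\kappa$-polyhedral spaces with curvature $\ge\kappa$ if and only if $\cosec M\ge\kappa$.
\end{corollary}

\parbf{About the proofs.}
The proof of \ref{local}(a) is omitted in \cite{P} as too technical.
Instead, Appendix B of that paper presents a related argument of Grigory Perelman for scalar curvature.
The smooth counterpart follows from a much more general theorem of Nina Lebedeva and Petrunin \cite{LP}.
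Their proof combines induction on dimension, Bochner-type formulas, DC calculus, and an integral bound on scalar curvature.

We use none of these tools.
In coordinates, the curvature tensor is a linear expression $Lg$ in the second derivatives of $g$, plus a term quadratic in the Christoffel symbols.
From $m+1$ squared distance functions we build a chart and an explicit convex function $u$ whose Hessian dominates these symbols.
Replacing $g$ by $g+m\,du^2$ absorbs the quadratic term.
The resulting inequality is linear in the second derivatives, so it survives uniform limits and ignores sets of codimension $3$.

The use of a function that is convex in a distance chart is Perelman's idea; see \cite[Appendix B]{P}.
In the smooth setting, Qixuan Hu \cite{Hu} also controls the quadratic term by the Hessian of one convex function, in order to estimate integrals of scalar curvature.
We round off singularities of codimension $2$ as it is done for edges in \cite{LMPS}.

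For sufficiency we keep the plan of \cite{P}, which relies on Gromov's $\Phi$-tensor \cite[3.1.5]{G}: first make $M$ a convex submanifold of high codimension, then make it polyhedral.
Both steps change.
The immersion has to be only almost isometric, so one explicit formula built from Nash's twists \cite{N} replaces the embedding theorem.
Further, we do not present $M$ as an intersection of hypersurfaces, which would force the normal bundle to be trivial.
We cut off small caps chart by chart, using maxima as in Richberg's patching \cite{R}, and let the cone that defines convexity widen a little at each of $m+1$ rounds.

\section{Notation and preliminaries}

\parbf{1.A. Polyhedral manifolds.}
Manifolds are connected and have no boundary.
Every polyhedral space below is homeomorphic to an $m$-manifold, and its $(m-2)$-simplices are called \emph{hyperedges}.
Such a $\kappa$-polyhedral space has curvature $\ge\kappa$ if and only if the total angle around each hyperedge is at most $2\pi$ \cite[Chapter 12]{AKP}.
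For noncomplete spaces, such as open neighborhoods, the curvature bound is understood locally.

The \emph{projective model} of $\MM^q[\kappa]$ is the standard chart in $\RR^q$ in which geodesics are straight; for $\kappa>0$ it covers an open hemisphere.
In this model the second fundamental form of a submanifold, taken modulo the tangent space, agrees with the Euclidean one.

An open cover is \emph{colored} if it is locally finite, its members have compact closures, and they are given colors $0,\dots,m$ so that members of one color are disjoint.
Every open cover of an $m$-manifold has a colored refinement: take the open stars of vertices in the barycentric subdivision of a fine triangulation.

\parbf{1.B. Two cones of tensors.}
The cone $\cS$ does not depend on a scalar product.
It is closed, since its generators of scalar curvature $1$ form a compact set.
It spans the space of curvature tensors, since these are determined by sectional curvatures.
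Note that
\begin{equation}\label{diag}
A=\sum_i a_i\,\xi_i^2\quad\Longrightarrow\quad A\wedge A=\sum_{i<j}a_ia_j\,(\xi_i\wedge\xi_j)^2.
\end{equation}
A nonzero linear functional that is nonnegative on $\cS$ is positive on some generator, and hence on $g\wedge g$.
Thus $g\wedge g\in\Int\cS$.

Let $\cC\subset S^2(S^2T^*)$ be the cone of finite sums of tensors $A\otimes A$ with $A\ge0$.
It has nonempty interior.
Consider the linear map
\[(\Pi\Phi)(X,Y,Z,W)=\Phi(X,Z,Y,W)-\Phi(X,W,Y,Z).\]
Its kernel is the space $S^4T^*$ of totally symmetric tensors.
Since $\Pi(A\otimes A)=A\wedge A$, formula \eqref{diag} gives $\Pi(\cC)=\cS$.
By convexity,
\begin{equation}\label{onto}
\Pi(\Int\cC)=\Int\cS.
\end{equation}
For a submanifold of $\MM^q[\kappa]$ with second fundamental form $s$, put $\Phi(X,Y,Z,W)=\langle s(X,Y),s(Z,W)\rangle$.
The Gauss formula reads $\Pi\Phi=\Rm-\kappa\,g\wedge g$.

\parbf{1.C. Curvature in coordinates.}
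For a field $h$ of quadratic forms on a domain in $\RR^m$, put
\[(Lh)_{ijkl}=\tfrac12\left(\partial_j\partial_kh_{il}+\partial_i\partial_lh_{jk}-\partial_i\partial_kh_{jl}-\partial_j\partial_lh_{ik}\right).\]
We write $\partial^2u$ for the coordinate Hessian and $\Hess u$ for the Riemannian one.
The Christoffel symbols of a metric $g$ form a vector-valued quadratic form $\Gamma$, and $\Hess u=\partial^2u-du(\Gamma)$.
Let $\Gamma_1,\dots,\Gamma_m$ be the components of $\Gamma$ in a $g$-orthonormal basis.

\begin{lemma}\label{linear}
For a smooth function $u$ and $h=g+m\,du^2$, we have
\[Lh-\Rm=\sum_{a=1}^m\left(\Gamma_a\wedge\Gamma_a+\partial^2u\wedge\partial^2u\right).\]
If $|\Gamma(v,v)|_g\le\partial^2u(v,v)$ for all $v$, then $Lh-\Rm\in\cS$.
\end{lemma}

\begin{proof}
The classical coordinate formula for curvature is $\Rm=Lg-\sum\Gamma_a\wedge\Gamma_a$, and differentiation gives $L(du^2)=\partial^2u\wedge\partial^2u$.
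This proves the identity.

If $-\partial^2u\le\Gamma_a\le\partial^2u$, then simultaneous diagonalization gives $\partial^2u=\sum\xi_i^2$ and $\Gamma_a=\sum b_i\xi_i^2$ with $|b_i|\le1$.
By \eqref{diag}, the $a$-th summand equals $\sum_{i<j}(1+b_ib_j)(\xi_i\wedge\xi_j)^2$.
\end{proof}

\parbf{1.D. Semiconcave functions.}
A function $f$ on a Riemannian manifold is \emph{$\lambda$-concave} if $f\circ\gamma(\tau)-\lambda\tau^2/2$ is concave for every unit-speed geodesic $\gamma$.
We need two standard facts.

Suppose that $\sec\ge\kappa$, and that every point of an open set $U$ is joined to a point $a$ by a minimizing geodesic.
Assume that all these geodesics have length at most $\ell$ and lie in one compact set.
By Hessian comparison, $\frac12\dist_a^2$ is $(1+\frac13|\kappa|\ell^2)$-concave in $U$.
By the first variation formula, its supergradients at $y\in U$ are the convex combinations of the vectors $-\gamma'(0)$, where $\gamma$ runs over minimizing geodesics from $y$ to $a$ parametrized by $[0,1]$.

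If $\lambda'>\lambda$, then near any compact set a $\lambda$-concave function $f$ is a uniform limit of smooth $\lambda'$-concave functions \cite[Section 2]{GW}.
By the concavity inequality, the gradients of these functions accumulate only at supergradients of $f$.

\parbf{1.E. Rounding the hyperedges.}
Let $P$ be a $\kappa$-polyhedral manifold with curvature $\ge\kappa$.
A point is \emph{regular} if its tangent cone is Euclidean.
The remaining points form a subcomplex $\Sigma$ of the $(m-2)$-skeleton.
Let $K$ be the intersection of $\Sigma$ with the $(m-3)$-skeleton.

A shortest path that starts at a regular point can meet $\Sigma$ only at its end.
Indeed, suppose that its first singular point is an interior point of the path.
The tangent cone there contains a line, and so it splits along this line.
The cone is smooth along one half of the line, hence it is Euclidean, a contradiction.

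Near a compact part of an open hyperedge, $P$ is isometric to a piece of the hypersurface $y_{m+1}=c\,|(y_1,y_2)|$ in the projective model of $\MM^{m+1}[\kappa]$, with $c\ge0$ determined by the total angle.
The coordinates $y_1,\dots,y_m$ extend the smooth structure of $P\setminus\Sigma$ to $P\setminus K$.
Replace $|(y_1,y_2)|$ by a smooth convex function that agrees with it outside the disc of radius $t$.
The new hypersurface is smooth and convex, so it has $\cosec\ge\kappa$ by the Gauss formula and \eqref{diag}.

Let $O$ be an open set with compact closure in $P\setminus K$.
For small $t$, this rounding defines a smooth metric $g_t$ with $\cosec\ge\kappa$ near $\bar O$.
These metrics are uniformly bi-Lipschitz to the original one and agree with it outside shrinking neighborhoods of $\Sigma$.

\begin{lemma}\label{round}
Let $a$ be a regular point, and let $C\subset B(a,R)\setminus K$ be compact, where the closed ball $\bar B(a,R)$ is compact.
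Suppose that $O$ contains all shortest paths from $C$ to $a$.
Then for small $t$ every point of $C$ is joined to $a$ by a minimizing geodesic of $(O,g_t)$.
As $t\to0$, any sequence of these geodesics subconverges, together with the lengths, to a shortest path of $P$.
\end{lemma}

A suitable $O$ exists, since the union of these shortest paths is compact and misses $K$.

\begin{proof}
Let $y_t\to y$ in $C$, and let $\gamma_t$ be a constant-speed curve in $(O,g_t)$ from $y_t$ to $a$ whose length is within $t$ of the infimum.
A shortest path $[ya]$ meets $\Sigma$ at most at $y$.
Hence the upper limit of the lengths of $\gamma_t$ is at most $\dist_a(y)$.
Pass to a subsequence that converges to a curve in $\bar O$.
The length of this curve is at most the lower limit of the lengths, because length is lower semicontinuous in $\MM^{m+1}[\kappa]$.
So the limit is a shortest path, and the lengths converge.

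In particular, for small $t$ all such almost minimizing curves stay in one compact subset of $O$.
Therefore minimizing geodesics exist.
\end{proof}

\parbf{1.F. Convex graphs of higher codimension.}
A cone is \emph{acute} if any two nonzero vectors in it have positive scalar product.
Equip $\RR^m\times\RR^k$ with an arbitrary scalar product, and put $\Delta=\{0\}\times[0,\infty)^k$.
Divide $\RR^m$ into wedges of angle less than $\pi$ around a subspace of codimension $2$.

\begin{lemma}\label{angle}
Let $G\colon\RR^m\to\RR^k$ be linear on each wedge and have convex components.
Suppose that, for every convex combination $A$ of the linear pieces of $G$, the projection of $\Delta$ to the orthogonal complement of the graph of $A$ is acute.
Then the total angle of the graph of $G$ around its hyperedge is at most $2\pi$.
\end{lemma}

\begin{proof}
Let $A_0$ be one of the pieces, so $G\ge A_0$ componentwise.
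For $0\le t\le1$, the graphs of $G_t=A_0+t(G-A_0)$ have a common hyperedge.
Denote their total angles by $\theta(t)$.
Since $\theta(0)=2\pi$, it suffices to show that $\theta'\le0$.

For each wall between two wedges of the graph of $G_t$, let $z$ be the unit vector in the wall orthogonal to the hyperedge.
Let $n^\pm$ be the inner unit normals to the wall in the two wedges.
The points $z$ are the vertices of a spherical polygon of length $\theta$, so
\[\theta'=-\sum_{\text{walls}}\langle n^++n^-,z'\rangle.\]
Since $G\ge A_0$, the vector $z'$ belongs to $\Delta$ modulo the span of the wall.
It remains to check that $\langle n^++n^-,v\rangle\ge0$ for $v\in\Delta$.

Let $A^\pm$ be the pieces of $G_t$ on the two wedges.
They agree on the wall, and $n^\pm$ project to opposite sides of it.
Hence some convex combination $A$ of $A^\pm$ has graph $E$ containing $n^+-n^-$.
This vector and the wall span $E$, so $n^++n^-\perp E$.
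On the other hand, $G_t\ge A$ gives $n^++n^-\in E+\Delta$.
Thus $n^++n^-$ lies in the projection of $\Delta$ to $E^\perp$, which is acute.
\end{proof}

\section{Proofs}

\parit{Proof of part (a) of the local theorem.}
Fix $p\in M$ and identify $T_pM$ with $\RR^m$; denote the standard metric of $\RR^m$ by $I$.
Let $e_0,\dots,e_m$ be the vertices of a regular simplex, normalized so that
\[\sum e_i=0,\qquad \sum\langle e_i,v\rangle\, e_i=v\quad\text{for all }v.\]
Then $|e_i|^2=\frac m{m+1}$.
For small $r>0$, set
\[\lambda=\tfrac1r+(6|\kappa|+1)\,r,\qquad \Lambda=(m+1)\lambda+r.\]

\parit{Step 1: the chart.}
Given smooth functions $f_0,\dots,f_m$ on any Riemannian $m$-manifold with metric $g$, put
\[x=-\sum f_i\,e_i,\qquad w=\sum f_i,\qquad u=\Lambda|x|^2-2w,\qquad h=g+m\,du^2.\]
Call the array $(f_i)$ \emph{good} at a point if $dx$ is invertible there and, in the coordinates $x$,
\[(m+1)\lambda\, g<\Lambda I,\qquad |e_i|_g<1,\qquad c_i:=1+dw(e_i)>\tfrac12.\]
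The coordinate components of $g^{-1}$ and $\nabla w$ are linear in the Gram matrix $\langle\nabla f_i,\nabla f_j\rangle$.
So goodness is an open condition on this matrix, and the components of $g$ and $h$ are continuous functions of this matrix and the values $f_i$.
Note also that
\begin{equation}\label{balance}
\sum c_i=m+1,\qquad \sum c_i\nabla f_i=0.
\end{equation}

Put $\mu_i=\lambda g-\Hess f_i$.
Since $\Gamma=-\Hess x$, we have $\partial^2w=\sum c_i\Hess f_i$.
Therefore
\begin{equation}\label{gamma}
\Gamma=-\sum\mu_i\,e_i,\qquad
\partial^2u=2\bigl(\Lambda I-(m+1)\lambda g\bigr)+2\sum c_i\mu_i.
\end{equation}
If the array is good and all $\mu_i\ge0$, then $|\Gamma(v,v)|_g\le\sum\mu_i(v,v)\le\partial^2u(v,v)$.
By Lemma \ref{linear},
\begin{equation}\label{key}
Lh-\Rm\in\cS\quad\text{for every good array of $\lambda$-concave functions.}
\end{equation}

On $M$, take $a_i=\exp_p(re_i)$ and $f_i=\frac1{2r}\dist_{a_i}^2$.
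At $p$ we have $x=0$, $dx=\mathrm{id}$, and $dw=0$, so the array is good there.
Also $\mu_i=O(r)$ at $p$.
By \eqref{gamma} and Lemma \ref{linear}, $Lh-\Rm=O(r^2)$ at $p$.
Since $\cS$ is closed, it suffices to prove that, for each fixed small $r$,
\begin{equation}\label{goal}
Lh-\kappa\,g\wedge g\in\cS\quad\text{at }p.
\end{equation}
Choose a compact neighborhood $W\subset B(p,r/2)$ of $p$ on which the array is good and which $x$ maps diffeomorphically onto a closed ball $D$ centered at $0$.
Fix a smooth function $\phi\ge0$ supported in the interior of $\frac12D$.

\parit{Step 2: removing the singularities.}
Let $P_n$ be the approximating spaces, identified with $M$ by the given homeomorphisms.
Let $K_n\subset P_n$ be the set from 1.E.
Choose regular points $a_{i,n}\to a_i$, and define Lipschitz maps $x_n\colon W\to\RR^m$ by the same formula as $x$, using the distances to $a_{i,n}$ in $P_n$.
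Then $x_n\to x$ uniformly.
From now on $n$ is large.

For fixed $n$, the $\delta$-neighborhood of $x_n(K_n\cap W)$ has volume $O(\delta^3)$, while a cutoff function at scale $\delta$ has second derivatives $O(\delta^{-2})$.
So there are smooth functions $\phi_n\ge0$ such that
\begin{equation}\label{cutoff}
\phi_n\to\phi\quad\text{in }W^{2,1}(\RR^m),
\end{equation}
and $\phi_n$ is supported in an open set $\Omega_n\subset\frac12D$ whose closure misses $x_n(K_n\cap W)$.

Let $C_n\subset W\setminus K_n$ be a compact neighborhood of $x_n^{-1}(\bar\Omega_n)$.
Let $C_n'\subset B(p,2r)\setminus K_n$ be a compact neighborhood of the union of all shortest paths from $C_n$ to the points $a_{i,n}$.
Apply Lemma \ref{round} to $C'_n$, with one set $O$ for all the points $a_{i,n}$.
Take a very small $t=t_n$, and put $f_{i,n}=\frac1{2r}\dist^2_{a_{i,n}}$, with the distance measured in $(O,g_t)$.
We can arrange the following:
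\begin{itemize}
\item on $C'_n$ these distances are as close as we wish to those of $P_n$;
\item the minimizing geodesics from $C_n$ to $a_{i,n}$ lie in $\Int C_n'$ and are $\frac1n$-close to shortest paths of $P_n$.
\end{itemize}
By 1.D with $\ell=4r$, the functions $f_{i,n}$ are $(\lambda-r)$-concave in $\Int C'_n$.

\parit{Step 3: the Gram matrices converge.}
Suppose that points $y_n\in C_n$ converge to $y$ along a subsequence, and let $v_{i,n}$ be a supergradient of $f_{i,n}$ at $y_n$.
We claim that
\[d_{ij,n}:=\langle v_{i,n},v_{j,n}\rangle-\langle\nabla_yf_i,\nabla_yf_j\rangle\to0.\]

Let $\gamma_n$ be any minimizing geodesic from $y_n$ to $a_{j,n}$, parametrized by $[0,1]$.
These geodesics converge to the unique shortest path $\gamma$ from $y$ to $a_j$ in $M$, and
\[f_{i,n}(\gamma_n(\tau))\le f_{i,n}(y_n)+\tau\,\langle v_{i,n},\gamma_n'(0)\rangle+\tfrac\lambda2\tau^2|\gamma_n'(0)|^2.\]
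Letting $n\to\infty$ and then $\tau\to0$, we get
\[\liminf\,\langle v_{i,n},\gamma_n'(0)\rangle\ge\langle\nabla_yf_i,\gamma'(0)\rangle=-r\,\langle\nabla_yf_i,\nabla_yf_j\rangle.\]
Since $v_{j,n}$ is a convex combination of vectors $-\gamma_n'(0)/r$, it follows that $\limsup d_{ij,n}\le0$.
On the other hand, by \eqref{balance} the positive numbers $c_i=c_i(y)$ satisfy
\[\sum_{i,j} c_ic_j\,d_{ij,n}=\Bigl|\sum_i c_iv_{i,n}\Bigr|^2\ge0.\]
The claim follows.

Using 1.D, replace $f_{i,n}$ near $C_n$ by very close smooth $\lambda$-concave functions.
The values and Gram matrices of the new arrays differ from those of $(f_i)$ by $o(1)$, uniformly on $C_n$.
In particular, the new arrays are good on $C_n$, and \eqref{key} applies to them.

\parit{Step 4: the limit.}
Let $\tilde x_n\colon C_n\to\RR^m$ be the map defined by the new array.
If the approximations above are close enough, it extends to a continuous map on $W$ so close to $x_n$ that $\tilde x_n^{-1}(\bar\Omega_n)\subset\Int C_n$ and $\tilde x_n\to x$ uniformly.
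By Brouwer's theorem, its image contains $\frac12D$.
Over $\Omega_n$ it is a proper local diffeomorphism, and hence a finite covering.

Take the coordinate expressions of $h$ and $g\wedge g$ for the new array and the rounded metric, and average them over the sheets of this covering.
We obtain smooth fields $h_n$ and $Q_n$ on $\Omega_n$.
By Step 3,
\[\sup_{\Omega_n}\bigl(|h_n-h|+|Q_n-g\wedge g|\bigr)\to0.\]
The rounded metrics have $\cosec\ge\kappa$ and $L$ is linear, so \eqref{key} gives $Lh_n-\kappa Q_n\in\cS$.
Integrating by parts twice and using \eqref{cutoff}, we get
\[\int\phi\,(Lh-\kappa\,g\wedge g)\,dx=\lim_{n\to\infty}\int\phi_n\,(Lh_n-\kappa Q_n)\,dx\in\cS.\]
Letting $\phi$ concentrate at $0$ proves \eqref{goal}.
\qed

\medskip

We turn to sufficiency.
After rescaling, we may assume that $\kappa<1$.
A cone is \emph{simplicial} if it is generated by linearly independent vectors; it need not have full dimension.

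\begin{proposition}\label{immersion}
Suppose $\cosec M\ge\kappa+\varepsilon$.
For every $\delta>0$ there is a smooth immersion $Y$ of $M$ into the projective model of some $\MM^q[\kappa]$ with the following properties.
\begin{itemize}
\item The induced metric lies between $g$ and $(1+\delta)g$.
\item There are continuous, linearly independent normal fields $\nu_0,\dots,\nu_l$ that generate an acute cone $S_p$ at each $p\in M$, and $s(v,v)\in S_p\setminus\{0\}$ for all nonzero $v\in T_pM$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix finitely many covectors on $\RR^m$ whose fourth powers span the quartic forms.
Then their squares span the quadratic forms.
After a linear change, the sum of these squares is $I$, so any metric near $I$ is their combination with smooth positive coefficients.
Use this in small charts, together with a partition of unity $\sum\chi_\alpha^2=1$ subordinate to a colored cover.
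We get a locally finite sum
\[g=\sum_{j\ge1}\rho_j^2\,d\psi_j^2,\]
where $\rho_j$ and $\psi_j$ are smooth and $\rho_j$ has compact support.
At every point, the tensors $d\psi_j^4$ with $\rho_j\ne0$ span $S^4T^*$.

For large constants $b_j$, put
\[Y_j=b_j^{-1}\rho_j\,e^{\mathrm ib_j\psi_j},\qquad Y_0=\Bigl(1-\sum b_j^{-2}\rho_j^2\Bigr)^{1/2}.\]
The functions $Y_j$ that come from one covector and one color have disjoint supports, so they can share one complex coordinate.
Thus we obtain a map $Y$ to a finite-dimensional unit sphere.
It induces the metric
\[\tilde g=g+\sum b_j^{-2}d\rho_j^2+dY_0^2,\]
which tends to $g$ locally in $C^2$ as the $b_j$ go to infinity, at any rates.
In this metric,
\[e^{-\mathrm ib_j\psi_j}\Hess Y_j=\bigl(b_j^{-1}\Hess\rho_j-b_j\rho_j\,d\psi_j^2\bigr)+\mathrm i\,\bigl(2\,d\rho_j\,d\psi_j+\rho_j\Hess\psi_j\bigr).\]
Since $\kappa<1$, the unit sphere is isometric to a geodesic sphere in the projective model of $\MM^q[\kappa]$.
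Regard $Y$ as a map to this model.
This subtracts $\kappa\,\tilde g\otimes\tilde g$ from its Euclidean $\Phi$-tensor, so
\[\Phi(v,v,v,v)=\sum b_j^2\rho_j^2\,d\psi_j(v)^4+O(|v|^4),\]
where the error is locally bounded independently of the $b_j$.

Let us show that $\Phi\in\Int\cC$ near a given point $p$ if the $b_j$ are large.
Near $p$, the Gauss formula shows that $\Pi\Phi$ is close to $\Rm_p-\kappa\,g\wedge g\in\Int\cS$.
By \eqref{onto}, we have $\Pi\Phi=\Pi\Phi_1$ for some $\Phi_1\in\Int\cC$ bounded independently of the $b_j$.
Then $\Phi-\Phi_1$ is totally symmetric, and so
\[\Phi-\Phi_1=\sum b_j^2\rho_j^2\,d\psi_j^4+O(1).\]
The error is a combination, with bounded coefficients, of those $d\psi_j^4$ for which $\rho_j(p)\ne0$.
For large $b_j$, the right-hand side is therefore a nonnegative combination of the tensors $d\psi_j^4=d\psi_j^2\otimes d\psi_j^2\in\cC$.
Hence $\Phi\in\Int\cC$.
Passing to a locally finite cover by such neighborhoods, we impose finitely many lower bounds on each $b_j$.
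So we can achieve $\Phi\in\Int\cC$ and $\tilde g\le(1+\delta)g$ on all of $M$.

It remains to find the normal fields.
Choose a continuous field of positive definite forms $A_0$ so small that $\Phi-A_0\otimes A_0\in\Int\cC$.
Locally, this difference stays in a fixed simplicial subcone of $\cC$.
By Carath\'eodory's theorem, it is locally a sum of terms $A\otimes A$ with continuous $A\ge0$, whose number is bounded in terms of $m$.
Using a colored cover as above, we get a finite decomposition
\[\Phi=\sum_{i=0}^lA_i\otimes A_i\]
with continuous $A_i\ge0$ on $M$.

Denote by $N$ the normal bundle.
The maps $s\colon S^2T\to N$ and $\mathbf A=(A_0,\dots,A_l)\colon S^2T\to\RR^{l+1}$ induce the same form $\Phi$ on $S^2T$.
This form is positive definite, since $\Phi\in\Int\cC$.
Increase $q$ by $l+1$, so that the normal bundle becomes $N\oplus\RR^{l+1}$.
The formula
\[\mathbf A(\sigma)+z\mapsto(s(\sigma),z),\qquad \sigma\in S^2T,\quad z\perp\operatorname{Im}\mathbf A,\]
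defines a continuous field of isometric embeddings of $\RR^{l+1}$ into this bundle.
The standard basis goes to orthonormal fields $n_i$ with $s=\sum A_i\,n_i$.
Choose a positive continuous function $\eta$ with $\eta\sum_{i\ge1}A_i<A_0$.
Then $\nu_0=n_0$ and $\nu_i=n_i+\eta\,n_0$ for $i\ge1$ are the required fields.
\end{proof}

\parit{Proof of the global theorem and of part (b) of the local theorem.}
Take $Y$ and $S_p$ from Proposition \ref{immersion}.
We say that a locally Lipschitz map $Z\colon M\to\RR^q$ is \emph{close} to $Y$ if $|Z-Y|+|dZ-dY|$ is almost everywhere below a suitably small positive continuous function.
We will construct a polyhedral immersion $Z$, arbitrarily close to $Y$, with all total angles at most $2\pi$.

\parit{Step 1: nested cones.}
Put $k=q-m$.
Let $\Delta\subset\RR^q$ be a $k$-dimensional simplicial cone whose span is transversal to $Y$ at $p$.
Denote by $\Delta(p)$ its projection to the normal space at $p$.
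For cones in the normal space, $C\prec C'$ means that $C\setminus\{0\}\subset\Int C'$.

There is a colored cover $\{U_\alpha\}$ with cones $\Delta_\alpha$ such that:
\begin{itemize}
\item[(i)] in linear coordinates $(x,y)\in\RR^m\times\RR^k$ with $\Delta_\alpha=\{0\}\times[0,\infty)^k$, the map $Y$ embeds a neighborhood of $\bar U_\alpha$ as a graph $y=F(x)$ over a ball, and $\partial^2F_i>0$ for all $i$;
\item[(ii)] $\Delta_\alpha(p)$ is acute for $p\in\bar U_\alpha$;
\item[(iii)] $\Delta_\alpha(p)\prec\Delta_\beta(p)$ if $p\in\bar U_\alpha\cap\bar U_\beta$ and $\alpha$ has a smaller color than $\beta$.
\end{itemize}

Indeed, any simplex has arbitrarily small neighborhoods that are simplices of full dimension.
So for each $p$ there is $\Delta$ such that $S_p\prec\Delta(p)$ and $\Delta(p)$ is as close to $S_p$ as we wish; in particular, $\Delta(p)$ is acute.
These conditions persist near $p$, and they give (i) and (ii) there.

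Construct in turn locally finite families $\mathcal F_m,\dots,\mathcal F_0$ of pairs $(B,\Delta)$.
Here $B$ is a compact set in a neighborhood of this kind, and in each family the interiors of the sets $B$ cover $M$.
When choosing $\Delta$ at $p$, require also that $\Delta(p)\prec\Delta'(p)$ for the finitely many pairs $(B',\Delta')$ of the earlier families with $p\in B'$.
Take the neighborhood so small that these relations persist and it misses all other sets $B'$ of those families.
Finally, choose a colored cover so fine that each $\bar U_\alpha$ lies in a set from every family.
If $\alpha$ has color $j$, take $\Delta_\alpha$ from the corresponding pair in $\mathcal F_j$.

\parit{Step 2: changing the chart.}
If $Z$ is close to $Y$, then in the coordinates (i) it embeds $U_\alpha$ as a graph $y=G(x)$ over an open set, and $G$ is close to $F$ in the same sense.
Call $Z$ \emph{$\alpha$-convex} at $p\in U_\alpha$ if all $G_i$ are convex near $x(Z(p))$.
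Call it \emph{polyhedral} at $p$ if $G$ is piecewise linear there; this does not depend on $\alpha$.

Suppose that $\alpha$ has a smaller color than $\beta$, and $p\in U_\alpha\cap U_\beta$.
We claim that \textit{if $Z$ is close to $Y$ and $\alpha$-convex at $p$, then it is $\beta$-convex at $p$.}

Use the coordinates of $\beta$.
By (iii), the components of $y-F(x)$ have positive derivatives in all directions of $\Delta_\alpha$ near the compact set $Y(\bar U_\alpha\cap\bar U_\beta)$.
So the components of $H=y-G(x)$ are nondecreasing in these directions near $Z(p)$.
The closeness needed for this does not depend on $p$.
By $\alpha$-convexity, any point on a short chord of the graph near $Z(p)$ has the form $Z(p')+v$, with $p'$ near $p$ and small $v\in\Delta_\alpha$.
Since $H(Z(p'))=0$, we get $H\ge0$ on the chord.
This is $\beta$-convexity.

\parit{Step 3: cutting off caps.}
Choose compact sets $V_\alpha\subset U_\alpha$ that still cover $M$.
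Start with $Z=Y$ and go through the colors in increasing order.
For each $\alpha$ of the current color, we change $Z$ on a compact subset of $U_\alpha$.
The new map will be $\alpha$-convex on $U_\alpha$, polyhedral on $V_\alpha$, and polyhedral wherever the old one was.

Before the change, $Z$ is already $\alpha$-convex at every $p\in U_\alpha$.
Indeed, if $p$ lies in no set treated earlier, then $Z=Y$ near $p$, and we use (i).
Otherwise, apply Step 2 to the last treated set that contains $p$.

Choose compact neighborhoods $Q\subset\Int Q'$ of $x(Y(V_\alpha))$ in $x(Y(U_\alpha))$.
Given $\eta>0$, let $\ell_i$ be the maximum of finitely many affine functions tangent to $F_i$ at points of $Q$, chosen so that $\ell_i>F_i-\eta$ on $Q$.
By strict convexity, $\ell_i\le F_i$ everywhere, and $\ell_i<F_i-3\eta$ outside $Q'$ if $\eta$ is small.
Assume that $Z$ is so close to $Y$ that $G$ is defined on a fixed neighborhood of $Q'$, $x(Z(V_\alpha))\subset\Int Q$, and $|G_i-F_i|<\eta$.
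Keep $x\circ Z$, and replace each $G_i$ by
\[\max\{G_i,\ \ell_i+2\eta\}.\]
This function is locally convex, equals $\ell_i+2\eta$ on $Q$, and equals $G_i$ outside $Q'$.
It is piecewise linear wherever $G_i$ was.
So the new map has the listed properties.

The new function differs from the smooth function $F_i$ by at most $2\eta$.
By convexity, its gradient is uniformly close to that of $F_i$ on $Q'$ when $\eta$ is small.
Thus the new map is as close to $Y$ as we wish, provided that the old one was close enough.
The cover is locally finite and there are only $m+1$ rounds, so the tolerances can be fixed in advance, in reverse order.

\parit{Step 4: the curvature bound.}
The final map $Z$ is polyhedral everywhere.
Hence the charts $x\circ Z$ define a piecewise linear structure on $M$, and $M$ has a locally finite triangulation whose simplices $Z$ maps to straight simplices.
These are geodesic simplices in $\MM^q[\kappa]$, so the length metric induced by $Z$ is $\kappa$-polyhedral.

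At an interior point of a hyperedge, $Z$ is $\alpha$-convex for the last treated set $U_\alpha$ containing this point.
The linear pieces of $G$ there, and so their convex combinations, are close to $dF$.
By (ii), Lemma \ref{angle} applies to the tangent cone of the graph, with the scalar product of $\MM^q[\kappa]$ at this point.
So the total angle is at most $2\pi$, and the metric has curvature $\ge\kappa$.

Finally, $\delta$ in Proposition \ref{immersion} is arbitrary, and $Z$ is arbitrarily close to $Y$.
Therefore the bi-Lipschitz constant between this metric and $g$ can be made arbitrarily close to $1$.
This proves \ref{global}.
Applying it to any connected open neighborhood of a point gives \ref{local}(b).
\qed

\section{Remarks and problems}

Up to a positive factor, the curvature tensor of $\CP^n$ is the average of $(\xi\wedge J\xi)^2$ over unit covectors $\xi$.
So $\cosec\CP^n\ge0$.
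By \ref{global}, for every $\varepsilon>0$ the canonical metric of $\CP^n$ is a Lipschitz limit of $(-\varepsilon)$-polyhedral metrics with curvature $\ge-\varepsilon$.
For $n=2$ this answers a question in \cite[Section 4]{P}.
The next question there asks for Euclidean polyhedral approximations of $\CP^2$ with curvature $\ge0$.
Our construction needs a strict inequality and does not decide it.

\medskip

We do not treat the analogs for upper curvature bounds discussed in \cite[Section 3]{P}.
In that setting shortest paths do pass through the singular set, so the proof of Lemma \ref{round} fails.
\textit{Is there an equally simple substitute for this lemma?}

\begin{thebibliography}{9}

\bibitem{AKP} S. Alexander, V. Kapovitch, and A. Petrunin, \textit{Alexandrov geometry: foundations}, Graduate Studies in Mathematics 236, Amer. Math. Soc., 2024.

\bibitem{GW} R. E. Greene and H. Wu, \textit{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979), 47--84.

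\bibitem{G} M. Gromov, \textit{Partial differential relations}, Springer, 1986.

\bibitem{Hu} Q. Hu, \textit{Scalar curvature integrals on geodesic balls}, arXiv:2610.29596.

\bibitem{LMPS} N. Lebedeva, V. Matveev, A. Petrunin, and V. Shevchishin, \textit{Smoothing 3-dimensional polyhedral spaces}, arXiv:1411.0307.

\bibitem{LP} N. Lebedeva and A. Petrunin, \textit{Curvature tensor of smoothable Alexandrov spaces}, arXiv:2202.13420.

\bibitem{N} J. Nash, \textit{$C^1$ isometric imbeddings}, Ann. of Math. (2) 60 (1954), 383--396.

\bibitem{P} A. Petrunin, \textit{Polyhedral approximations of Riemannian manifolds}, arXiv:2207.07559; earlier version in Turkish J. Math. 27 (2003).

\bibitem{R} R. Richberg, \textit{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.

\end{thebibliography}

\end{document}
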